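# Inner faithful flat models of $S_N^+$ for every $N$, and Temperley–Lieb Hadamard matrices in almost every order

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *magic unitary* $u\in M_N(M_d(\mathbb C))$ is a matrix of projections whose rows and columns sum to $1$. It defines a representation of $C(S_N^+)$. Its *Hopf image* $G(u)\subset S_N^+$ is the smallest quantum subgroup through which this representation factors, and $u$ is *inner faithful* if $G(u)=S_N^+$.

Following Banica and Nechita [BN], call $u$ *flat* if $d=N$ and all entries have rank one. Two complex Hadamard matrices $H,K$, with rows $H_i,K_j$, give the flat magic unitary
$$u^{H,K}_{ij}=\operatorname{Proj}(H_i/K_j).$$
It is *split* in the sense of [BN], and *fully split* if $K=H$. We write $G_H=G(u^{H,H})$.

### Previous results

Banica and Nechita computed the law of the main character for their fully split Weyl models with $N=n^2$. It is the law of $|\operatorname{Tr}|^2$ on $U_n$ [BN, Theorem 4.3]. For $n\ge3$ its third moment is $6$ rather than the Catalan number $5$, so these models are not inner faithful. They conjectured that the universal flat model $\pi_N:C(S_N^+)\to M_N(C(X_N))$, where $X_N$ is the space of all flat magic unitaries, is inner faithful for all $N\geq5$ and faithful for $N=4$ [BN, Conjecture 5.7].

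The strongest later results that I know are the following.

* Brannan, Chirvasitu and Freslon [BCF] proved that $\pi_N$ is inner faithful for $N\le5$ and $N\ge10$. For these $N$ they also showed that a direct sum of at most three flat magic unitaries is inner faithful. They left $6\le N\le9$ open.
* Bisch and Nicoara proved that the spin model subfactor of $H$ has Temperley–Lieb standard invariant, which is equivalent to $G_H=S_N^+$, for most of Petrescu's matrices of order $7$ [BiN1] and for real Hadamard matrices of order $N\equiv4\pmod 8$, $N>4$ [BiN2]. In particular the conjecture holds for $N=7$. Their method uses congruences for the profile of $H$, and they apply it to several other families. See also [Ni].

### New results

**Theorem A.** *For every $N\ge4$ there is a single flat magic unitary that is inner faithful. If $N$ is composite, it can be chosen split. In particular, Conjecture 5.7 of [BN] holds for all $N$.*

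**Theorem B.** *Suppose that $N=6$, or that $N$ has at least three prime factors counted with multiplicity. Then there is a complex Hadamard matrix $H$ of order $N$ with $G_H=G_{H^T}=S_N^+$.*

*Explicitly, let $N=p_1\cdots p_r$ with $p_s$ prime and $r\ge3$. Let $A=\mathbb Z_{p_1}\times\dots\times\mathbb Z_{p_r}$, with standard generators $g_s$, and put $L_s=g_{s+1}+\langle g_s\rangle$, with indices modulo $r$. For every transcendental $q$ with $|q|=1$, one can take*
$$H_{xy}=q^{R_{xy}}\prod_{s=1}^r e^{2\pi\mathrm i x_sy_s/p_s},\qquad R_{xy}=\sum_{s=1}^r[x\in L_s]\,[y_s=0]\qquad(x,y\in A).\tag{1}$$

Here $[\,\cdot\,]$ is $1$ if the condition holds and $0$ otherwise.

**Theorem C.** *For every $N\ge4$ there is an inner faithful representation $C(S_N^+)\to M_2(\mathbb C)$.*

In all these models the main character is free Poisson, so its moments are the smallest possible. The dimension $2$ in Theorem C is optimal, because one-dimensional representations have classical Hopf image.

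The orders in Theorem B have natural density one, by Landau's estimate for integers with at most two prime factors. The planar algebra of the spin model subfactor of $H$ consists of the fixed-vector spaces of $G_H$ [Ba2, Theorem 14.22]. We therefore obtain:

**Corollary.** *For a set of integers $N$ of density one, there is a spin model subfactor of index $N$ with Temperley–Lieb standard invariant and principal graph $A_\infty$.*

Individual orders may overlap with the families of [BiN1, BiN2]. What is new is the statement for every $N$ in Theorems A and C, and the uniform construction in almost every order in Theorem B. Theorem B says nothing about primes $N\ge7$ or products of two primes $N\ge9$. I do not address the convergence of the Sinkhorn algorithm of [BN].

The method is to deform a commutative magic unitary. Limits of fixed vectors along the deformation are killed by certain twisted derivations. The main step, Theorem 3.3, shows that one such derivation, together with the classical permutations, already forces a vector to be fixed by $S_N^+$.

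## 2. Notation and quoted results

Throughout, $N\ge4$ and $V=\mathbb C^N$. Inner products are linear in the first variable. Permutations act on $V$ by $\sigma e_j=e_{\sigma(j)}$, and on $V^{\otimes k}$ by $\sigma^{\otimes k}$. Functions on the $N$ points act on $V$ as diagonal matrices.

For a magic unitary $u$, put
$$\operatorname{Fix}_k(u)=\Big\{\xi\in V^{\otimes k}:\ \sum_{j_1,\dots,j_k}u_{i_1j_1}\cdots u_{i_kj_k}\,\xi_{j_1\dots j_k}=\xi_{i_1\dots i_k}1\ \text{ for all }i_1,\dots,i_k\Big\}.$$
Let $NC_k\subset V^{\otimes k}$ be the space of $S_N^+$-fixed vectors. It is spanned by the noncrossing partition vectors, and $NC_k\subset\operatorname{Fix}_k(u)$ for every $u$.

We use three published results on quantum groups.

**(F1)** $\operatorname{Fix}_k(u)$ is the space of $G(u)$-fixed vectors in $V^{\otimes k}$. Moreover, $u$ is inner faithful if and only if $\operatorname{Fix}_k(u)=NC_k$ for all $k$. This is the Tannakian description of the Hopf image [BB2, BBS].

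**(F2)** There is no quantum group strictly between $S_4$ and $S_4^+$ [BB1].

**(F3)** For $n\ge5$, $S_n^+$ is topologically generated by $S_n$ and $S_{n-1}^+$. That is, in any finite-dimensional representation of $S_n^+$, a vector fixed by both subgroups is fixed by $S_n^+$ [BCF]. The case $n=5$ rests on [Ba1, Theorem 7.10].

## 3. Twisted derivations

Let $g\in S_N$, and let $f$ be a $g$-invariant function, so that $f$ and $g$ commute on $V$. Define an operator on $V^{\otimes k}$ by
$$D(g,f)=\sum_{m=1}^k1^{\otimes(m-1)}\otimes(g-1)f\otimes g^{\otimes(k-m)}.$$
It is linear in $f$ and does not depend on the values of $f$ at fixed points of $g$. It satisfies
$$D(g,1)=g^{\otimes k}-1,\qquad \sigma D(g,f)\sigma^{-1}=D(\sigma g\sigma^{-1},f\circ\sigma^{-1}).\tag{2}$$

Choose an orthogonal basis of $V$ consisting of joint eigenvectors of $g$ and $f$. If $gv_m=\lambda_mv_m$ and $fv_m=\mu_mv_m$, then $v_1\otimes\dots\otimes v_k$ is an eigenvector of $D(g,f)$ with eigenvalue
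$$\sum_{m=1}^k\mu_m(\lambda_m-1)\lambda_{m+1}\cdots\lambda_k.\tag{3}$$
Thus $D(g,f)$ is normal. For real $f$ its adjoint is $D(g^{-1},f)$, so these two operators have the same kernel.

For $\xi\in V^{\otimes k}$, let $\Sigma(\xi)\subset S_N$ be its stabilizer. For $g\in\Sigma(\xi)$, put
$$\mathcal F_g(\xi)=\{f:\ f\text{ is $g$-invariant and }D(g,f)\xi=0\}.$$
By (2), this vector space contains the constants and is invariant under the centralizer of $g$ in $\Sigma(\xi)$.

**Lemma 3.1.** *Let $g\in\Sigma(\xi)$ have prime order $p$, and suppose that $1_C\in\mathcal F_g(\xi)$ for a $g$-invariant set $C$. Let $g_C$ be the permutation equal to $g$ on $C$ and to the identity elsewhere. Then $g_C\in\Sigma(\xi)$.*

*Proof.* Let $\omega=e^{2\pi\mathrm i/p}$. Consider a basis tensor that occurs in $\xi$, and write $\lambda_m=\omega^{a_m}$. Then $\mu_m\in\{0,1\}$ and (3) vanishes. Divide (3) by $\omega-1$ and apply the ring homomorphism $\mathbb Z[\omega]\to\mathbb F_p$, $\omega\mapsto1$. This gives $\sum_m\mu_ma_m\equiv0\pmod p$. The permutation $g_C$ multiplies the basis tensor by $\omega^{\sum\mu_ma_m}$, so it fixes it. ∎

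**Lemma 3.2.** *If $\Sigma(\xi)=S_N$ and $1_{\{1,2\}}\in\mathcal F_{(12)(34)}(\xi)$, then $\xi\in NC_k$.*

*Proof.* Use the joint eigenbasis
$$a=e_1-e_2,\quad b=e_3-e_4,\quad e_1+e_2,\quad e_3+e_4,\quad e_5,\dots,e_N.$$
To a basis vector $v$ with eigenvalues $(\lambda,\mu)$ attach the matrix $M(v)=\begin{pmatrix}1&\mu(\lambda-1)\\0&\lambda\end{pmatrix}$. Then
$$M(a)=\begin{pmatrix}1&-2\\0&-1\end{pmatrix},\qquad M(b)=\begin{pmatrix}1&0\\0&-1\end{pmatrix},$$
and $M(v)=1$ for the other basis vectors. The product of these two involutions has infinite order, so they generate $\mathbb Z_2*\mathbb Z_2$.

The second column of $M(v_1)\cdots M(v_k)$ has entries (3) and $\lambda_1\cdots\lambda_k$. For a basis tensor occurring in $\xi$, these are $0$ and $1$. Hence the letters $a,b$ in such a tensor spell a word that is trivial in $\mathbb Z_2*\mathbb Z_2$.

Take noncommuting projections $P,Q\in M_2(\mathbb C)$ and form the magic unitary
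$$u=\operatorname{diag}\left(\begin{pmatrix}P&1-P\\1-P&P\end{pmatrix},\begin{pmatrix}Q&1-Q\\1-Q&Q\end{pmatrix},1,\dots,1\right).$$
In our basis of $V$ it is diagonal, with entry $2P-1$ at $a$, entry $2Q-1$ at $b$, and entry $1$ elsewhere. Since $2P-1$ and $2Q-1$ are involutions, $\xi\in\operatorname{Fix}_k(u)$.

Now take the direct sum of the representation $u$ and the evaluations at all permutations of $\{1,2,3,4\}$. Its Hopf image is a nonclassical quantum subgroup of $S_4^+$ containing $S_4$, so it equals $S_4^+$ by (F2). By (F1), $S_4^+$ fixes $\xi$. Applying (F3) for $n=5,\dots,N$ shows that $S_N^+$ fixes $\xi$. ∎

**Theorem 3.3.** *Suppose that $\Sigma(\xi)$ contains the alternating group. Let $g\in\Sigma(\xi)$ and $1_C\in\mathcal F_g(\xi)$, where $g$ moves some point of $C$ and some point outside $C$. Assume either that $\Sigma(\xi)=S_N$, or that some odd permutation commutes with $g$ and preserves $C$. Then $\xi\in NC_k$.*

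The proof builds a derivation attached to a double transposition. It uses a symmetrized braided commutator, of the kind familiar from Nichols algebras and from Pareigis's Lie algebras in Yetter–Drinfeld modules.

*Proof.* Choose $a\in C$ and $b\notin C$, both moved by $g$. Put
$$f=1_C,\qquad\tau=(a\ b),\qquad h=\tau g^{-1}\tau,\qquad f'=f\circ\tau,\qquad h'=ghg^{-1}.$$
The points $a,b,ga,gb$ are distinct, so
$$w:=gh=h'g=(ga\ \ gb)(a\ \ b)$$
is a double transposition. Define, on all tensor powers of $V$ simultaneously,
$$X=D(g,f),\quad Y=D(h,f'),\quad Y'=gYg^{-1},\quad B=XY-Y'X,\quad Z=B+wBw^{-1}.$$
A subscript will indicate the tensor power.

*Step 1: $Z\xi=0$.* Under either assumption, every $S_N$-conjugate of $X$ is a $\Sigma(\xi)$-conjugate of $X$, and so kills $\xi$. By normality, every conjugate of $X^*=D(g^{-1},f)$ also kills $\xi$. Hence $X\xi=Y\xi=0$ and $B\xi=0$. The even permutation $w$ fixes $\xi$, so $Z\xi=0$.

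*Step 2: $Z$ satisfies a twisted Leibniz rule.* Write $\Delta T$ for $T_{l+m}$, viewed as an operator on $V^{\otimes l}\otimes V^{\otimes m}$. We have
$$\Delta X=X\otimes g+1\otimes X,\qquad\Delta Y=Y\otimes h+1\otimes Y,\qquad\Delta Y'=Y'\otimes h'+1\otimes Y'.$$
Multiplying out and using $Y'g=gY$ gives
$$\Delta B=B\otimes w+1\otimes B+\big(Y\otimes Xh-Y'\otimes h'X\big).$$
Since $Y$ commutes with $h$ and $X$ commutes with $g$,
$$wYw^{-1}=Y',\qquad w(Xh)w^{-1}=ghXg^{-1}=h'X.$$
As $w^2=1$, conjugation by $w\otimes w$ interchanges the two terms in the parenthesis, and so changes its sign. Therefore $\Delta Z=Z\otimes w+1\otimes Z$. By induction,
$$Z_k=\sum_{m=1}^k1^{\otimes(m-1)}\otimes Z_1\otimes w^{\otimes(k-m)}.\tag{4}$$

*Step 3: $Z=D(w,F)$ for some $F$.* Let $\mathsf m:V\otimes V\to V$ be pointwise multiplication. The relation $T_1\mathsf m=\mathsf mT_2$ holds for permutations. It holds for $X$, because
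$$f\cdot(g\varphi\cdot g\psi-\varphi\psi)=f\cdot(g\varphi-\varphi)\cdot g\psi+\varphi\cdot f\cdot(g\psi-\psi),$$
and likewise for $Y$. It is preserved by linear combinations and products, so it holds for $Z$. Applied to $e_j\otimes e_j$, it gives
$$Z_1e_j=(Z_1e_j)\cdot(e_{w(j)}+e_j).$$
So $Z_1e_j$ is supported on $\{j,w(j)\}$, and it vanishes if $w(j)=j$. Its coordinates sum to zero, since this is true of every vector in the range of $X_1$ or $Y'_1$.

It follows that $Z_1=(w-1)F$, where $F(j)=-(Z_1)_{jj}$. The function $F$ is $w$-invariant because $Z_1$ commutes with $w$. By (4), $Z=D(w,F)$.

*Step 4: computation of $F$.* We have
$$B_1=f\,(w-g-h+1)\,f'-(f'\circ g^{-1})\,(w-h'-g+1)\,f.$$
The permutations $g,h,h'$ have the same support. Each $j\in\{a,b,ga,gb\}$ is therefore moved by all of $w,g,h,h'$, and for these $j$,
$$(B_1)_{jj}=f(j)\big(f'(j)-f'(g^{-1}j)\big).$$
Since $f'$ is the indicator of $(C\setminus\{a\})\cup\{b\}$, this entry is $-1$ at $a$, $+1$ at $ga$, and $0$ at $b$ and $gb$. Hence $F=1$ on $\{a,b\}$ and $F=-1$ on $\{ga,gb\}$.

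By Step 1, $F\in\mathcal F_w(\xi)$. The function $(1+F)/2$ agrees with $1_{\{a,b\}}$ on the support of $w$, so $1_{\{a,b\}}\in\mathcal F_w(\xi)$. Lemma 3.1 gives $(a\ b)\in\Sigma(\xi)$, whence $\Sigma(\xi)=S_N$. After relabelling the points, Lemma 3.2 applies. ∎

## 4. Curves through commutative magic unitaries

Let $I\ni0$ be an open interval, and put $q=e^{\mathrm it}$. Call a family of magic unitaries $u(t)\in M_N(M_d(\mathbb C))$, $t\in I$, an *admissible curve* if:

* its scalar entries are real-analytic functions of $t$ that are algebraic over the function field $\mathbb Q(q)$;
* there are an orthonormal basis $(\varepsilon_\alpha)$ of $\mathbb C^d$ and permutations $\sigma_\alpha$ with $u_{ij}(0)\varepsilon_\alpha=\delta_{i,\sigma_\alpha(j)}\varepsilon_\alpha$.

For $\alpha\ne\beta$, put
$$g_{\alpha\beta}=\sigma_\alpha^{-1}\sigma_\beta,\qquad f_{\alpha\beta}(j)=\big\langle u'_{\sigma_\beta(j),j}(0)\,\varepsilon_\beta,\varepsilon_\alpha\big\rangle.$$

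**Proposition 4.1.** *Each $f_{\alpha\beta}$ is $g_{\alpha\beta}$-invariant. Let*
$$E_k=\{\xi\in V^{\otimes k}:\ \sigma_\alpha\in\Sigma(\xi)\text{ for all }\alpha,\ \ f_{\alpha\beta}\in\mathcal F_{g_{\alpha\beta}}(\xi)\text{ for all }\alpha\ne\beta\}.$$
*If $E_k\subset NC_k$ for all $k$, then $u(t)$ is inner faithful for every $t\in I$ such that $e^{\mathrm it}$ is transcendental.*

*Proof.* Let $U_{\alpha\beta}(t)\in M_N(\mathbb C)$ have entries $\langle u_{ij}(t)\varepsilon_\beta,\varepsilon_\alpha\rangle$. Then $U_{\alpha\beta}(0)=\delta_{\alpha\beta}\sigma_\alpha$.

Fix $\alpha\ne\beta$ and put $W=U'_{\alpha\beta}(0)$. Differentiating $u_{ij}^2=u_{ij}$ gives
$$W_{ij}=W_{ij}\big(\delta_{i,\sigma_\alpha(j)}+\delta_{i,\sigma_\beta(j)}\big).$$
The columns of $W$ sum to zero, so $W=(\sigma_\beta-\sigma_\alpha)f_{\alpha\beta}$. Its rows also sum to zero, which says that $f_{\alpha\beta}$ is $g_{\alpha\beta}$-invariant.

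Next, put
$$U^{(k)}_{\alpha\beta}=\sum_{\gamma_1,\dots,\gamma_{k-1}}U_{\alpha\gamma_1}\otimes U_{\gamma_1\gamma_2}\otimes\dots\otimes U_{\gamma_{k-1}\beta}.$$
Then $\operatorname{Fix}_k(u(t))$ is the solution space of the linear system
$$\big(U^{(k)}_{\alpha\beta}(t)-\delta_{\alpha\beta}\big)\xi=0\qquad\text{for all }\alpha,\beta.\tag{5}$$
We have $U^{(k)}_{\alpha\beta}(0)=\delta_{\alpha\beta}\sigma_\alpha^{\otimes k}$. For $\alpha\ne\beta$, the derivative at $0$ is
$$\sum_{m=1}^k\sigma_\alpha^{\otimes(m-1)}\otimes W\otimes\sigma_\beta^{\otimes(k-m)}=\sigma_\alpha^{\otimes k}D(g_{\alpha\beta},f_{\alpha\beta}).$$

Divide the equations (5) with $\alpha\ne\beta$ by $t$. The resulting system is analytic on $I$, is equivalent to (5) for $t\ne0$, and has solution space $E_k$ at $t=0$. By semicontinuity of rank, (5) has rank at least $N^k-\dim NC_k$ for small $t\ne0$. So some minor $\mathcal M(t)$ of (5) of this size is not identically zero.

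The function $\mathcal M$ is algebraic over $\mathbb Q(q)$, and the analytic functions on $I$ form an integral domain. There is thus a relation $\sum_na_n(q)\mathcal M^n=0$ with $a_n\in\mathbb Q[q]$ and $a_0\ne0$. If $\mathcal M(t)=0$, then $a_0(e^{\mathrm it})=0$.

For transcendental $e^{\mathrm it}$ we conclude that $\dim\operatorname{Fix}_k(u(t))\le\dim NC_k$ for every $k$. Since $NC_k\subset\operatorname{Fix}_k(u(t))$, the two spaces are equal, and (F1) applies. ∎

All the curves below are defined at $t=1$, and $e^{\mathrm i}$ is transcendental by Lindemann's theorem. So $t=1$ always gives an explicit example.

## 5. Two-dimensional models, and flat models of prime order

Let $\sigma_1,\sigma_2\in S_N$, let $g=\sigma_1^{-1}\sigma_2$, and let $C$ be a union of nontrivial cycles of $g$. Let $P_j(t)\in M_2(\mathbb C)$ be the projection onto $(\cos t,\sin t)$ if $j\in C$, and onto $(1,0)$ otherwise. Define
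$$u_{ij}(t)=\delta_{i,\sigma_1(j)}P_j(t)+\delta_{i,\sigma_2(j)}\big(1-P_j(t)\big).\tag{6}$$
The entries are projections and the columns sum to $1$. The rows sum to $1$ because $P_{g(j)}=P_j$. This is an admissible curve, with $g_{12}=g$ and $f_{12}=-1_C$.

**Proof of Theorem C.** Take $\sigma_1=(1\,2\,\cdots\,N)$, $g=(12)(34)$ and $C=\{1,2\}$. Let $\xi\in E_k$. Lemma 3.1 gives $(12)\in\Sigma(\xi)$. Since also $\sigma_1\in\Sigma(\xi)$, we have $\Sigma(\xi)=S_N$. Lemma 3.2 gives $\xi\in NC_k$, and Proposition 4.1 applies. ∎

**Proposition 5.1.** *For every prime $N\ge5$ there is an inner faithful flat magic unitary.*

*Proof.* Take $\sigma_1=\mathrm{id}$, $\sigma_2=g=(12)(3\,4\,\cdots\,N)$ and $C=\{1,2\}$. As $g$ has no fixed point, $\sigma_1,\sigma_2$ are the rows of a Latin rectangle. By M. Hall's completion theorem, it extends to a Latin square with rows $\sigma_1,\dots,\sigma_N$. (Modifying part of a Latin square is also the idea used in [BCF].)

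Form the direct sum of (6) and the one-dimensional magic unitaries $\sigma_3,\dots,\sigma_N$. For each $(i,j)$ exactly one $\alpha$ satisfies $\sigma_\alpha(j)=i$, so this admissible curve consists of flat magic unitaries.

For $\xi\in E_k$, the group $\Sigma(\xi)$ is transitive of prime degree and contains the transposition $g^{N-2}=(12)$. It is therefore $S_N$. Theorem 3.3 gives $\xi\in NC_k$, and Proposition 4.1 applies. ∎

## 6. Deformations of Fourier matrices

Let $N=p_1\cdots p_r$ with $p_s$ prime and $r\ge2$. Take $A=\prod_s\mathbb Z_{p_s}$ as the set of $N$ points, and identify elements of $A$ with translations. The Fourier matrix of $A$ is
$$\chi(x,y)=\prod_se^{2\pi\mathrm ix_sy_s/p_s}.$$

**Lemma 6.1.** *Suppose that $A\subset\Sigma(\xi)$ and that, for each $s$, the space $\mathcal F_{g_s}(\xi)$ contains the indicator of a coset of $\langle g_s\rangle$. Then $\xi\in NC_k$.*

*Proof.* By translation, $1_{\langle g_s\rangle}\in\mathcal F_{g_s}(\xi)$. By Lemma 3.1, $\Sigma(\xi)$ contains the $p_s$-cycle $c_s$ that adds $g_s$ on $\langle g_s\rangle$ and fixes all other points.

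We claim that $\Sigma(\xi)$ is primitive. A block system is translation invariant, so it consists of the cosets of a subgroup $A_0$. Suppose that $A_0\ne0$ and $g_s\notin A_0$. Then $A_0\cap\langle g_s\rangle=0$, since $p_s$ is prime. So $c_s$ fixes a nonzero point of the block $A_0$ but sends $0$ outside it, which is impossible. Thus $A_0=0$ or $A_0=A$.

The supports of $c_1$ and $c_2$ meet in exactly one point, so their commutator is a $3$-cycle. By Jordan's theorem, a primitive group containing a $3$-cycle contains the alternating group.

We now apply Theorem 3.3 with $g=g_1$ and $C=\langle g_1\rangle$. If some $p_s=2$, then $c_s$ is a transposition and $\Sigma(\xi)=S_N$. Otherwise $g_1$ has at least three cycles, all of odd length. Interchanging two cycles other than $C$, by a translation and its inverse, gives an odd permutation that commutes with $g_1$ and preserves $C$. So the hypotheses hold in both cases. ∎

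Let $H(t)$ be an analytic curve of Hadamard matrices, with entries algebraic over $\mathbb Q(q)$ and $H(0)=\chi$. Define $R^H$ and $\rho^H_g$ by
$$H'_{xy}(0)=\mathrm iR^H_{xy}\,\chi(x,y),\qquad\rho^H_g(x)=\frac1N\sum_yR^H_{xy}\,\chi(g,y).$$

**Lemma 6.2.** *For two such curves $H,K$, possibly equal, the curve $u^{H(t),K(t)}$ is admissible. Every $\xi\in E_k$ satisfies $A\subset\Sigma(\xi)$ and $\rho^H_g,\rho^K_g\in\mathcal F_g(\xi)$ for all $g\in A\setminus\{0\}$.*

*Proof.* Put $\varepsilon_\alpha=N^{-1/2}\chi(\alpha,\cdot)$. Then $u_{xx'}(0)=\operatorname{Proj}(\varepsilon_{x-x'})$, so $\sigma_\alpha$ is translation by $\alpha$.

The entry $u_{x+\beta,x}(t)$ is the projection onto the unit vector $v(t)=N^{-1/2}H_{x+\beta}(t)/K_x(t)$, and $v(0)=\varepsilon_\beta$. For $g=\beta-\alpha\ne0$ this gives
$$f_{\alpha\beta}(x)=\langle v'(0),\varepsilon_\alpha\rangle=\mathrm i\big(\rho^H_g(x+\beta)-\rho^K_g(x)\big).$$
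For fixed $g$, this function lies in $\mathcal F_g(\xi)$ for every $\beta$. Averaging over $\beta$ makes the first term constant, so $\rho^K_g\in\mathcal F_g(\xi)$. Taking $\beta=0$ then gives $\rho^H_g\in\mathcal F_g(\xi)$. ∎

We use a standard way of introducing parameters into Hadamard matrices (compare [Di, Sz]). Let $L=x_0+\langle g_s\rangle$. The rows of $\chi$ indexed by $L$ form an orthogonal basis of the space of functions $y\mapsto\chi(x_0,y)\varphi(y_s)$, with $\varphi$ arbitrary. Multiplication by $q^{[y_s=0]}$ is a unitary that preserves this space. Applying it to these rows therefore gives a Hadamard matrix.

We call this *deforming along $L$*. It does not change the span of the rows in $L$, so it can be done simultaneously along pairwise disjoint cosets, in different directions.

### Proof of Theorem B for $r\ge3$

The cosets $L_s=g_{s+1}+\langle g_s\rangle$ are pairwise disjoint. Indeed, let $s\ne s'$. Since $r\ge3$, we may assume $s'\ne s+1$, after interchanging $s$ and $s'$ if necessary. Then the coordinate $x_{s+1}$ is $1$ on $L_s$ and $0$ on $L_{s'}$.

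Deforming along all the $L_s$ gives the matrix (1), which is therefore Hadamard. Here $R^H=R$, and orthogonality of characters gives
$$\rho^H_{g_s}=\frac1{p_s}1_{L_s}.$$
Lemmas 6.2 and 6.1, with $K=H$, give $E_k\subset NC_k$. By Proposition 4.1, $G_H=S_N^+$ for transcendental $q$.

Now consider the curve $H^T$, and let $\xi$ belong to its space $E_k$. We have
$$\rho^{H^T}_{g_j}(x)=\sum_{s\ne j}\frac{p_s}N\,\chi(g_j,g_{s+1})\,[x_s=0].$$
Average over translations in all coordinates other than $s$, and then translate in the coordinate $s$. This shows that $[x_s=c]\in\mathcal F_{g_j}(\xi)$ for all $s\ne j$ and all $c$. By Lemma 3.1, $\Sigma(\xi)$ contains the maps
$$T_{j,s,c}:x\mapsto x+[x_s=c]\,g_j\qquad(s\ne j).$$

Fix $j$. The translations and the maps $T_{l,s,c}$ with $l,s\ne j$ commute with $g_j$. We claim that they generate a doubly transitive group on $A/\langle g_j\rangle$, which has $r-1\ge2$ coordinates. The maps with $c\ne0$ fix $0$. Given a point with $x_s\ne0$, they allow us first to set every other coordinate to $1$, and then to set $x_s$ to $1$. So the stabilizer of $0$ is transitive on the nonzero points, which proves the claim.

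The functions on $A/\langle g_j\rangle$ modulo constants therefore form an irreducible module for this group. The space $\mathcal F_{g_j}(\xi)$ is invariant and contains a nonconstant function, so it contains every $g_j$-invariant function. Lemma 6.1 and Proposition 4.1 give $G_{H^T}=S_N^+$. ∎

### Proof of Theorem B for $N=6$

For $0<|z|<2$, let $z_\pm=\frac z2\big(1\pm\mathrm i\sqrt{4|z|^{-2}-1}\big)$ be the two unimodular numbers with sum $z$. For $|t|<\pi/2$, put
$$a=q(\mathrm i\sin t-1),\qquad b=q(\mathrm i\sin t+1),\qquad c=-q\cos t.$$
Matolcsi and Szöllősi [MS, §3] showed that the symmetric matrix
$$H(t)=\begin{pmatrix}
1&1&1&1&1&1\\
1&-1&q&q&-q&-q\\
1&q&a_+&a_-&c_+&c_-\\
1&q&a_-&a_+&c_-&c_+\\
1&-q&c_+&c_-&b_+&b_-\\
1&-q&c_-&c_+&b_-&b_+
\end{pmatrix}$$
is Hadamard. Its entries are analytic in $t$ and algebraic over $\mathbb Q(q)$.

Label the rows by $00,10,01,02,11,12\in\mathbb Z_2\times\mathbb Z_3$, and the columns by $00,10,02,01,12,11$. Then $H(0)=\chi$. At $t=0$ the moduli of $a,b,c$ have derivative zero, and their arguments have derivatives $0,2,1$ respectively. Hence
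$$R^H=\begin{pmatrix}
0&0&0&0&0&0\\
0&0&1&1&1&1\\
0&1&0&0&1&1\\
0&1&0&0&1&1\\
0&1&1&1&2&2\\
0&1&1&1&2&2
\end{pmatrix}.$$
With $\omega=e^{2\pi\mathrm i/3}$, we have $\chi(g_1,\cdot)=(1,-1,1,1,-1,-1)$ and $\chi(g_2,\cdot)=(1,1,\omega^2,\omega,\omega^2,\omega)$. Applying $\frac16R^H$ to these vectors gives
$$\rho^H_{g_1}=\tfrac12\big(1_{\langle g_1\rangle}-1\big),\qquad\rho^H_{g_2}=\tfrac13\big(1_{\langle g_2\rangle}-1\big).$$
Lemmas 6.2 and 6.1 and Proposition 4.1 give $G_{H(t)}=S_6^+$ for transcendental $q$. Since the displayed matrix is symmetric, the same holds for its transpose. ∎

### Proof of Theorem A

For prime $N$, use Proposition 5.1. If $N$ has at least three prime factors, use $u^{H,H}$ with $H$ as in (1).

If $N=p_1p_2$, let $H$ be $\chi$ deformed along $\langle g_1\rangle$, and let $K$ be $\chi$ deformed along $\langle g_2\rangle$. Then
$$\rho^H_{g_1}=\frac1{p_1}1_{\langle g_1\rangle},\qquad\rho^K_{g_2}=\frac1{p_2}1_{\langle g_2\rangle}.$$
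By Lemmas 6.2 and 6.1 and Proposition 4.1, the split magic unitary $u^{H,K}$ is inner faithful for transcendental $q$.

Finally, every flat model factors through $\pi_N$, so $\pi_N$ is inner faithful for all $N\ge4$. For the same reason, the faithfulness of $\pi_4$ follows from the known faithfulness of the Pauli model, due to Banica and Collins (see [BN, Proposition 2.1]). This proves Conjecture 5.7 of [BN]. ∎
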